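\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\mc}{\mathcal}
\newcommand{\nn}{\mathbb{N}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\hh}{\mathbb{H}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\la}{\lambda}
\newcommand{\pl}{\partial}
\newcommand{\sr}{\mathsf{r}}
\newcommand{\sk}{\mathsf{k}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\dn}{\partial_{\mathbf{n}}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\res}{\operatorname{Res}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title[Sharp bounds for the number of resonances]{Sharp bounds for the number of resonances on geometrically finite hyperbolic manifolds}
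\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a sharp upper bound for the resonance counting function $N(R)$ of a geometrically finite hyperbolic manifold $\Gamma\backslash\hh^{n+1}$. It is the sum of $\mc O(R^{n+1})$ and an explicit term built from the small divisors of the cusp holonomy. We give examples that attain this term with its exact constant. It follows that $N(R)=\mc O(R^{n+1})$ in dimension three, and in all dimensions under a very weak Diophantine condition. In each dimension $n+1\ge4$, however, $N(R)$ can exceed any prescribed function along a sequence of radii.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $X=\Gamma\backslash\hh^{n+1}$ is a geometrically finite hyperbolic manifold \cite{Bow} of infinite volume. By a theorem of Guillarmou-Mazzeo \cite[Thm.~1.1]{GM}, the resolvent
\[R_X(s)=(\Delta_X-s(n-s))^{-1}\]
continues from $\re s>n/2$ to a meromorphic family of operators $C_0^\infty(X)\to C^\infty(X)$ on $\cc$, with poles of finite rank. These poles are the \emph{resonances}, and we count them by
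\[N_X(R):=\sum_{|s_0-n/2|\le R}m_X(s_0),\qquad m_X(s_0):=\rank\res_{s_0}R_X(s).\]

The bound suggested by Weyl's law is
\begin{equation}\label{weyl}
N_X(R)=\mc O(R^{n+1}).
\end{equation}
It is due to Guillop\'e-Zworski \cite{GZ1} for surfaces, and to Patterson-Perry \cite{PP}, who rely on Fried \cite{Fr}, for convex co-compact groups. For conformally compact manifolds that are hyperbolic near infinity its proof was completed by Borthwick \cite{Bor}, after work of Guillop\'e-Zworski \cite{GZ2} and Cuevas-Vodev \cite{CV}. J\'ez\'equel \cite{Je} extended it to even asymptotically hyperbolic manifolds with analytic ends. Less is known when there are cusps of non-maximal rank. Guillarmou \cite{Gu} gave a polynomial bound for rational cusps, and Guillarmou-Mazzeo \cite[\S1.2]{GM} suggested that polynomial growth might require a Diophantine condition in general. The best estimate we know of is that of Borthwick-Guillarmou \cite{BG}, which we now recall.

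Consider a cusp of rank $k$, and put $q=n-k$. In suitable half-space coordinates $(x,y,z)\in\rr^+\times\rr^q\times\rr^k$, its stabilizer has a subgroup of finite index of the form
\begin{equation}\label{cuspgroup}
\Gamma^c=\{\gamma_v;\ v\in L\},\qquad \gamma_v(x,y,z)=(x,A_vy,z+v).
\end{equation}
Here $L\subset\rr^k$ is a lattice, and the \emph{holonomy} $v\mapsto A_v\in{\rm O}(q)$ is a homomorphism. We fix such a subgroup for each cusp, taking the whole stabilizer when possible. The homogeneous harmonic polynomials of degree $m$ on $\rr^q$ have a basis $\{Y_{mp}\}$ of joint eigenfunctions of the $A_v$. A \emph{mode} is a triple $I=(m,p,\xi)$, with $\xi\in\rr^k$, such that $Y_{mp}(y)e^{i\xi\cdot z}$ is $\Gamma^c$-invariant. We set $b_I:=|\xi|$. The main theorem of \cite{BG} is
\begin{equation}\label{BGbound}
N_X(R)\le C\,\Lambda_X(2R)^{n+2}/R,
\end{equation}
where, with the supremum taken over the modes of all cusps,
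\[\Lambda_X(u)=2\langle u\rangle\log\langle u\rangle+\sup_{b_I\ne0,\ 1\le m\le u}\bigl[2(u-m)\log(1/b_I)-2m\log m\bigr].\]
If the non-zero $b_I$ satisfy $b_I>cm^{-\gamma}$, this gives $\mc O(R^{n+1}(\log R)^{n+2})$. Two questions are left open in \cite{BG}: whether the logarithms can be removed, even for rational holonomy, and whether very small $b_I$ really produce resonances. We show that the answer to both is yes. The relevant quantity is
\begin{equation}\label{Mdef}
\mc M_X(R):=\frac2\pi\sum_{\substack{\text{cusps}\\ k<n}}\ \sum_{0<b_I<1}\log\frac1{b_I}\ \sum_{j\ge0}\Bigl(R^2-\bigl(m+2j+\tfrac q2\bigr)^2\Bigr)_+^{1/2}.
\end{equation}
Each cusp contributes $\mc O(R^q)$ non-zero terms. Hence a dilation of the cusp coordinates changes $\mc M_X(R)$ only by $\mc O(R^{n})$, which affects none of the statements below.

\begin{theorem}\label{main}
For every geometrically finite $X=\Gamma\backslash\hh^{n+1}$ there is a constant $C$ such that for $R\ge1$,
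\begin{equation}\label{mainbound}
\int_1^R\frac{N_X(t)}t\,dt\le\int_1^R\frac{\mc M_X(t)}t\,dt+CR^{n+1}.
\end{equation}
In particular, $N_X(R)=\mc O(R^{n+1})$ if each cusp, of rank $k$ say, satisfies
\begin{equation}\label{dioph}
b_I\ge\exp\bigl(-C(1+m)^{k+1}\bigr)\quad\text{whenever }b_I\neq0.
\end{equation}
\end{theorem}

Condition \eqref{dioph} is much weaker than the Diophantine condition of \cite{BG}. It holds whenever the holonomy is finite, so \eqref{weyl} is true for all geometrically finite hyperbolic $3$-manifolds. Since $\mc M_X(t)/t$ is non-decreasing, \eqref{mainbound} implies
\begin{equation}\label{pointwise}
N_X(R)\le C_\epsilon\bigl(R^{n+1}+\mc M_X((1+\epsilon)R)\bigr),\qquad\epsilon>0.
\end{equation}
For $1\le m\le3R/2$ and $b_I\ne0$ we have $\log(1/b_I)\le\Lambda_X(2R)/R$. Thus the right side of \eqref{BGbound} can always be replaced by $C(R^{n+1}+R^{n-1}\Lambda_X(2R))$.

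Neither term in \eqref{mainbound} can be improved, and the coefficient $2/\pi$ in \eqref{Mdef} is exact.

\begin{theorem}\label{lower}
Let $1\le k\le n-2$. There are a lattice $\Gamma_0\subset{\rm SO}_0(k+1,1)$ and a homomorphism $h:\Gamma_0\to\zz^k$ with the following property. For any homomorphism $\sigma:\zz^k\to{\rm SO}(n-k)$ with infinite image, the group
\[\Gamma=\{(\gamma,\sigma(h(\gamma)));\ \gamma\in\Gamma_0\}\subset{\rm SO}_0(k+1,1)\times{\rm SO}(n-k)\subset{\rm SO}_0(n+1,1)\]
defines a geometrically finite manifold $X$ whose cusps have rank $k$, and
\[N_X(R)\ge\mc M_X(R)+cR^{n+1}\]
for some $c>0$ and all large $R$.
\end{theorem}

For irrational $\theta$, let $X_\theta$ be the manifold obtained when $\sigma(l_1,\dots,l_k)$ is the rotation of a fixed $2$-plane by the angle $2\pi l_1\theta$. Write $\|t\|=\dist(t,\zz)$.

\begin{cor}\label{liouville}
Let $1\le k\le n-2$ and $\alpha\ge k+1$. Then
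\[N_{X_\theta}(R)=\mc O(R^{n-k+\alpha})\quad\Longleftrightarrow\quad\log\frac1{\|m\theta\|}=\mc O(m^\alpha).\]
For any function $\Psi:\rr^+\to\rr^+$, we have $\limsup_{R\to\infty}N_{X_\theta}(R)/\Psi(R)=\infty$ for a residual set of $\theta$.
\end{cor}

So \eqref{weyl} holds for all geometrically finite manifolds of dimension $n+1$ if and only if $n+1\le3$. In higher dimensions there is no universal bound on the growth of $N_X$, and the exponent $k+1$ in \eqref{dioph} is optimal. The lower bound of Theorem~\ref{lower} cannot hold for every $X$, because $\Gamma^c\backslash\hh^{n+1}$ has $\mc O(R^{q+1})$ resonances whatever its holonomy \cite{BG}. We do not know whether $\mc M_X$ gives a lower bound, up to constants, for every non-elementary group.

The proof of Theorem~\ref{main} replaces the parametrices of \cite{GZ2,GM,BG}, which depend on the size of the disk, by a single Fredholm equation valid for all $s$. It comes from Green's formula on overlapping domains, as in Schwarz's alternating method. Several of the ingredients are borrowed. The use of holomorphic function spaces goes back to the transfer operators of Ruelle and Fried \cite{Fr}, and analyticity at infinity is also the key to \cite{Je}. Gaining a dimension by concentrating the error on a hypersurface is the idea of \cite{CV}. The cancellation of poles in Lemma~\ref{pairing} parallels \cite{GZ2}, and the decomposition of a cusp into modes comes from \cite{GM}. We estimate these modes one at a time, so that a small $b_I$ affects only a few factors of the determinant. Behind Theorem~\ref{lower} is the accumulation of eigenvalues of a twisted Laplacian as the twist becomes trivial at a cusp. For $\Gamma_0(4)$ this was studied by Selberg \cite{Se} and by Bruggeman-Fraczek-Mayer \cite{BFM}.

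In \S\ref{setup.sec} we choose the domains and the Hilbert space. The neighbourhoods of infinity, regular and cuspidal, are treated together in \S\ref{ends.sec}. Theorem~\ref{main} is proved in \S\ref{global.sec}, and Theorem~\ref{lower} and Corollary~\ref{liouville} in \S\ref{lower.sec}. The Appendix contains the estimates on special functions.

\section{Geometry and setup}\label{setup.sec}

\subsection{Notations and parameters}
In the coordinates $w=(x,y,z)$ we allow any $0\le k\le n$, and we write
\[\mu=x^2,\qquad\varrho^2=\mu+y^2,\qquad\la=s-\tfrac n2,\qquad\kappa=s-\tfrac k2 .\]
For a complex vector, $y^2=\sum y_i^2$ and $|y|$ is the Hermitian norm. We fix $a=10n$ and $\varrho_0=200n^2$. Constants $C,c>0$ never depend on $s$. To absorb the poles of Gamma factors we measure $s$ by
\[\sr=\sr(s):=|s|+n+2+\log\frac1{d(s)},\qquad d(s):=\dist(\re s,\tfrac12\zz).\]
Estimates involving $\sr$ are asserted for $d(s)>0$ and $|\la|\ge n$.

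We say that an operator $K$ between Hilbert spaces has \emph{size at most $E$} if it is a sum of rank one operators $T_i$ with $\sum_i\log(1+\|T_i\|)\le E$. Such an operator is trace class, and size is subadditive. If $K$ maps a space to itself, then
\begin{equation}\label{size}
\log|\det(I-K)|\le E.
\end{equation}
Indeed, for $T_i=\langle\cdot,e_i\rangle f_i$, the trace of $\bigwedge^lK$ is the sum over $i_1<\dots<i_l$ of the numbers $\langle f_{i_1}\wedge\dots\wedge f_{i_l},e_{i_1}\wedge\dots\wedge e_{i_l}\rangle$, each bounded by $\|T_{i_1}\|\cdots\|T_{i_l}\|$. Sizes will be estimated with the elementary inequality
\begin{equation}\label{sum}
\sum_{\beta\in\nn_0^p}\log\bigl(1+e^E2^{-|\beta|}\bigr)\le C\min\bigl(e^E,(1+|E|)^{p+1}\bigr),\qquad E\in\rr,\quad 0\le p\le n.
\end{equation}

\subsection{Charts at infinity}
Let $\Omega\subset S^n$ be the domain of discontinuity, and let $\overline X=\Gamma\backslash(\hh^{n+1}\cup\Omega)$. Fix a non-empty open set $O\Subset X$. A \emph{chart of rank $k$} consists of half-space coordinates and a subgroup $\Gamma^c\subset\Gamma$ of the form \eqref{cuspgroup}, trivial if $k=0$. We require that $\{x=0,\ \varrho\ge1\}\subset\Omega$, and that $\{\varrho\ge1\}$ does not meet the lift of $\overline O$. The \emph{inner region} of the chart is $\{x\ge0,\ \varrho_0<\varrho<\infty\}$. Charts need not embed in $X$.

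Geometric finiteness means that $\overline X$ is the union of a compact set and finitely many standard cusp regions. These are the images of sets $\{x\ge0,\ \varrho\ge c\}\subset\hh^{n+1}\cup\Omega$, where $c$ may be taken arbitrarily large; see \cite{Bow} or \cite[\S2]{GM}. After a dilation, each cusp therefore gives a chart. Moreover, each point of $\Omega$ lies in the inner region of a chart of rank $0$. To see this, take a small closed half-space around the point, and choose coordinates in which the half-space is $\{\varrho\ge1\}\cup\{\infty\}$ and the point has $\varrho=2\varrho_0$. By compactness, we can fix charts numbered $j=1,\dots,J$, one for each cusp and the others of rank $0$, whose inner regions cover all of $\overline X$ except a compact subset of $X$.

In the $j$-th chart, let $\mc F$ be a fundamental parallelepiped of $L$, and define
\begin{gather*}
\Sigma_j=\{x>0,\ \varrho=1,\ z\in\mc F\},\\
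\mc W_j=\bigl\{(\mu,y,z)\in\cc^{n+1};\ \re\mu>-1,\ \re\mu+|\re y|^2>\varrho_0^2,\ |\im(\mu,y,z)|<1\bigr\}.
\end{gather*}
The set $\mc W_j$ is connected. If $q\ge1$, we parametrize $\Sigma_j$ by $(\mu,\omega,z)$, where $y=\sqrt{1-\mu}\,\omega$ and $\omega\in S^{q-1}$. For $W\subset\mc W_j$ we put $W^+=\{w\in\hh^{n+1};\ (x^2,y,z)\in W\}$.

\begin{lemma}\label{pieces}
There are $\delta\in(0,\frac14)$, bounded open sets $W_j\subset\mc W_j$, and smooth domains $O\Subset X_0\Subset X_1\Subset X$ with $\Sigma_0:=\pl X_1$ real analytic, for which the following holds. Each $\Sigma_j$, $0\le j\le J$, has a finite partition into Borel pieces $P$, each of one of these types.
\begin{enumerate}
\item[(i)] $j\ge1$, $P=\Sigma_j\cap\{\mu>\delta\}$, and $P$ projects into $X_0$.
\item[(ii)] $j=0$, and a neighbourhood of $\overline P$ lifts to a relatively compact subset of some $W_i^+$.
\item[(iii)] $j\ge1$ and $P=\{0<\mu\le\delta,\ (\omega,z)\in\Theta\}$. Some $\gamma\in\Gamma$, written in the variables $(\mu,y,z)$ from chart $j$ to a chart $i$, extends holomorphically to a neighbourhood of
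\[\{(\mu,\sqrt{1-\mu}\,\omega,z);\ \mu\in\cc,\ |\mu|\le2\delta,\ (\omega,z)\in\overline\Theta\}\]
and maps it into $W_i$. Moreover $x\circ\gamma=xe^\varphi$, with $\varphi$ holomorphic on this neighbourhood.
\end{enumerate}
\end{lemma}

\begin{proof}
An ideal boundary point of $\Sigma_j$ lies in $\Omega$, so some $\gamma\in\Gamma$ maps it into an inner region. Write $\mathbf y=(y,z)$. As $\gamma$ is a M\"obius map, $(x\circ\gamma)/x$ is either constant or of the form $c/(\mu+(\mathbf y-\mathbf y_0)^2)$, and $\mathbf y\circ\gamma$ is rational in $(\mu,\mathbf y)$ with the same denominator. The denominator is positive at our point, since its image is finite. So the properties in (iii) hold near the point, with $\mc W_i$ in place of $W_i$. Compactness of $S^{q-1}\times\overline{\mc F}$ gives $\delta$ and the pieces of type (iii).

Next take $X_0$ so large that (i) holds and that $X\setminus X_0$ is covered by the inner regions. We obtain $X_1$ by approximating the defining function of a larger smooth domain by an analytic function. Compactness of $\Sigma_0$ gives the pieces of type (ii). Finally, let $W_i$ be the intersection of $\mc W_i$ with a large ball.
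\end{proof}

\subsection{Cauchy data}
Let $\mc H_0=H^{n+3}(X_0)\subset C^1(\overline X_0)$. For $j\ge1$, let $\mc H_j$ be the space of square integrable holomorphic functions on $W_j$. Set $\mc H=\bigoplus_{j=0}^J\mc H_j$.

Given $s$, an element $\bu=(u_0,\dots,u_J)\in\mc H$ defines \emph{local functions}: $u_0$ on $X_0$, and $x^su_i(x^2,y,z)$ on $W_i^+$. They need not agree on overlaps. Near each piece $P$, let $u$ be the pull-back of the local function assigned to $P$ by Lemma~\ref{pieces}. This gives piecewise defined \emph{Cauchy data} $(u,\dn u)$ on every $\Sigma_j$. The hyperbolic unit normal $\mathbf n$ points into $X_1$ if $j=0$, and into $\{\varrho>1\}$ if $j\ge1$. With $dS$ the hyperbolic area, we write
\[[\phi,\bu]_j:=\int_{\Sigma_j}(u\,\dn\phi-\phi\,\dn u)\,dS .\]

\section{Green's formula in the neighbourhoods of infinity}\label{ends.sec}

In this section we work in one chart $j\ge1$, of rank $k\in[0,n]$. By \cite[Lemma~2.1]{GZ2}, the resolvent kernel of $\hh^{n+1}$ is
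\begin{equation}\label{G}
G_s(w,w')=\frac1{2\pi^{n/2}}\sum_{l\ge0}\frac{\Gamma(s+2l)\,(2\tau)^{-s-2l}}{l!\,\Gamma(\la+l+1)},\qquad
\tau=\frac{x^2+x'^2+|y-y'|^2+|z-z'|^2}{2xx'},
\end{equation}
where $\tau$ is the hyperbolic cosine of the distance. For $\re s>n$, the model resolvent is $R_j(s;w,w')=\sum_{v\in L}G_s(w,\gamma_vw')$. Our aim is to continue and estimate the map $\bu\mapsto[R_j(s;w,\cdot),\bu]_j$.

\subsection{Solutions with prescribed boundary values}
Let $\mc B$ be the Banach space of bounded holomorphic functions on $\{(y,z)\in\cc^n;\ |y|<a,\ |\im z|<a\}$. Let $\Delta_0\ge0$ be the flat Laplacian in $(y,z)$. A series $x^s\sum\mu^lg_l(y,z)$ is annihilated by $\Delta-s(n-s)$ exactly when
\begin{equation}\label{recursion}
4l(\la+l)g_l=\Delta_0g_{l-1},\qquad l\ge1 .
\end{equation}
For $f\in\mc B$ we therefore set
\[\mc P_sf:=\sum_{l\ge0}\frac{\mu^lf_l}{\Gamma(\la+l+1)},\qquad f_l:=\frac{\Delta_0^lf}{4^l\,l!}.\]
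Cauchy's estimate on polydisks of radius $a/(2\sqrt n)$ gives
\begin{equation}\label{fl}
|f_l|\le\frac{n^l(2l)!}{4^l\,l!}\Bigl(\frac{4n}{a^2}\Bigr)^l\|f\|\le25^{-l}\,l!\,\|f\|\qquad\text{for }|y|\le4,\ |\im z|\le4 .
\end{equation}
By Lemma~\ref{gamma},
\begin{equation}\label{gl}
l!/|\Gamma(\la+l+1)|\le3^le^{C\sr}\sr^{-\re s}.
\end{equation}
For $s$ in any compact set, the left side of \eqref{gl} grows at most polynomially in $l$. So $\mc P_sf$ converges for $|\mu|\le2$ and is entire in $s$.

\begin{lemma}\label{pairing}
The pairing $\ell_s(f,\bu):=[x^s\mc P_sf,\bu]_j$, defined for $\re s>n$, extends to an entire family of bounded bilinear forms on $\mc B\times\mc H$, and $\|\ell_s\|\le e^{C\sr}\sr^{-\re s}$.
\end{lemma}

\begin{proof}
For the piece of type (i) this follows from \eqref{fl} and \eqref{gl}. On a piece of type (iii) we have $u=x^sg$ with $g=e^{s\varphi}\,u_i\circ\gamma$. Also
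\[\dn=xV,\qquad V=2\mu\pl_\mu+y\cdot\pl_y,\qquad dS=\tfrac12x^{-n-1}(1-\mu)^{q/2-1}d\mu\,d\omega\,dz .\]
The contribution of this piece is thus
\[\int_\Theta\ \sum_{l\ge0}\int_0^\delta\frac{\mu^{\la+l}h_l}{\Gamma(\la+l+1)}\,d\mu\,d\omega\,dz,\qquad
h_l=\tfrac12(1-\mu)^{q/2-1}\bigl(g\,(2l+y\cdot\pl_y)f_l-f_l\,Vg\bigr).\]
For fixed $(\omega,z)$, the function $h_l$ is holomorphic in $|\mu|\le2\delta$. By \eqref{fl} and Cauchy's estimate, its Taylor coefficients in $\mu$ satisfy
\[|h_{lp}|\le Ce^{C|s|}(2\delta)^{-p}\,20^{-l}\,l!\,\|f\|\,\|\bu\|.\]
Integrating term by term, the sum over $l$ becomes
\[\sum_{l,p\ge0}\frac{h_{lp}\,\delta^{\la+l+p+1}}{(\la+l+p+1)\,\Gamma(\la+l+1)}.\]
Each term is entire, since $1/\Gamma(\la+l+1)$ vanishes at $\la=-l-p-1$. The series converges locally uniformly in $s$. The norm bound follows from \eqref{gl} and $|\la+l+p+1|\ge d(s)$.
\end{proof}

\subsection{Expansion of the model resolvent}
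Put $Q=\mu+(y-y')^2$. The definition of $\mc W_j$ gives
\begin{equation}\label{ReQ}
\re Q\ge\varrho_0^2/2\qquad\text{for }(\mu,y,z)\in\mc W_j,\ y'\in\cc^q,\ |y'|\le\varrho_0/10 .
\end{equation}
Hence, for $\re s>n$, the series
\[\sk_s(w;y',z'):=\frac{\Gamma(s)}{2\pi^{n/2}}\sum_{v\in L}\bigl(\mu+(y-A_vy')^2+(z-z'-v)^2\bigr)^{-s}\]
defines a bounded holomorphic function of $w=(\mu,y,z)\in W_j$ with values in $\mc B$.

Let $w\in W_j^+$. By \eqref{G}, $(xx')^{-s}G_s(w,\gamma_vw')$ is real analytic in $(\mu',y',z')$ for $0\le\mu'<2$, $|y'|<2$. At $\mu'=0$ it equals the $v$-th term of $\sk_s/\Gamma(\la+1)$, and its Taylor coefficients in $\mu'$ obey \eqref{recursion}. Therefore
\begin{equation}\label{factor}
R_j(s;w,w')=(xx')^s\,\bigl(\mc P_s\sk_s(w;\cdot)\bigr)(w')\qquad\text{for $w'$ near $\Sigma_j$}.
\end{equation}
We define $K_j(s):\mc H\to\mc H_j$ by $K_j(s)\bu(w):=\ell_s(\sk_s(w;\cdot),\bu)$. Then
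\begin{equation}\label{layer}
x^sK_j(s)\bu(w)=[R_j(s;w,\cdot),\bu]_j,\qquad w\in W_j^+,\ \re s>n.
\end{equation}

Choose orthonormal complex linear forms $\zeta_1,\dots,\zeta_q$ with $\zeta_p(A_vy)=e^{i\theta_p\cdot v}\zeta_p(y)$. Here $\theta_p$ lies in the torus $\mathbb T=\rr^k/2\pi L^*$, where $L^*$ is the dual lattice. Put $\theta_\beta=\sum\beta_p\theta_p$. The function $\zeta^\beta(y)e^{i\xi\cdot z}$ is $\Gamma^c$-invariant exactly when $(\beta,\xi)$ belongs to
\[\mc N:=\{(\beta,\xi)\in\nn_0^q\times\rr^k;\ \xi+\theta_\beta=0\text{ in }\mathbb T\}.\]
If $k=0$, only $\xi=0$ occurs. If $q\ge1$, the homogeneous polynomials of degree $l$ have two eigenbases: the $\zeta^\beta$ with $|\beta|=l$, and the $(y^2)^iY_{mp}$ with $m+2i=l$. Each character occurs equally often in the two. So the contribution of a cusp to \eqref{Mdef} is
\begin{equation}\label{Mmono}
\frac2\pi\sum_{(\beta,\xi)\in\mc N,\ 0<|\xi|<1}\log\frac1{|\xi|}\,\Bigl(R^2-\bigl(|\beta|+\tfrac q2\bigr)^2\Bigr)_+^{1/2}.
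\end{equation}

Denote by $\{f\}_\beta$ the coefficient of $\zeta^\beta(y')$ in the Taylor series of $f$ at $y'=0$. We apply Poisson summation to each Taylor coefficient of $\sk_s$, using $\Gamma(s)Z^{-s}=\int_0^\infty t^{s-1}e^{-tZ}dt$. The result is
\begin{equation}\label{expansion}
\sk_s(w;y',z')=\frac{\pi^{-q/2}}{2|\mc F|}\sum_{(\beta,\xi)\in\mc N}\{p_{|\xi|}(Q)\}_\beta\,e^{-i\xi\cdot z}\ \zeta^\beta(y')e^{i\xi\cdot z'},
\end{equation}
where
\begin{equation}\label{pb}
p_b(Q):=\int_0^\infty t^{\kappa-1}e^{-tQ-b^2/4t}\,dt .
\end{equation}
The function $p_b$ is entire in $s$ for $b>0$, and $p_0(Q)=\Gamma(\kappa)Q^{-\kappa}$.

\subsection{Resolvent estimates}
The small divisors enter through the function
\[\Phi_j(t):=2\sum_{(\beta,\xi)\in\mc N,\ 0<|\xi|<1}\bigl(t-|\beta|-\tfrac q2\bigr)_+\log\frac1{|\xi|}.\]
It vanishes if $k=0$, and it is $\mc O(|t|)$ if $k=n$.

\begin{prop}\label{Kj}
The operator $K_j(s)$ extends to a meromorphic family of trace class operators on $\cc$. Its poles are simple and lie in $k/2-\nn_0$, and the residue at $k/2-l$ has rank $\mc O((1+l)^q)$. The size of $K_j(s)$ is at most $C\sr^{n+1}+\Phi_j(-\re\la)$.
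\end{prop}

\begin{proof}
Each term of \eqref{expansion} is a function of $w$ times an element of $\mc B$. Through $\ell_s$ it gives a rank one operator $T_{\beta\xi}:\mc H\to\mc H_j$. Write $b=|\xi|$. The polydisk $\{|\zeta_p|\le2a\}$ lies in $\{|y'|\le\varrho_0/10\}$, so
\begin{equation}\label{cauchy}
|\{f\}_\beta|\,\|\zeta^\beta\|_{\mc B}\le2^{-|\beta|}\sup_{|y'|\le\varrho_0/10}|f| .
\end{equation}
We also have $|e^{i\xi\cdot(z'-z)}|\le e^{(a+1)b}$.

\medskip\emph{Case I}: $b\ge1$. By \eqref{ReQ} and the inequality $t\varrho_0^2/4+b^2/8t\ge\varrho_0b/3$, the substitution $t=\sr u$ gives
\[|p_b(Q)|\le e^{-\varrho_0b/3}\,\sr^{\re\kappa}\int_0^\infty u^{\re\kappa-1}e^{-2\sr u-b^2/(8\sr u)}\,du .\]
Since $|\re\kappa-1|\le\sr$, the integral over $u\ge1$ is at most $1$. For $u\le1$ the integrand is at most $(8\sr^2/b^2)^{\sr}$, because $e^{-t}\le(\sr/t)^\sr$ for $t>0$. The factor $\sr^{\re s}$ cancels against Lemma~\ref{pairing}, and $\varrho_0/3\ge a+2$. We obtain
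\[\|T_{\beta\xi}\|\le2^{-|\beta|}\exp\bigl(C\sr+2\sr\log^+(\sr/b)-b\bigr).\]
For each $\beta$ and each integer $i\ge1$, at most $Ci^{k-1}$ values of $\xi$ have $i\le b<i+1$. By \eqref{sum}, the sum of these operators has size at most
\[C+C\sr^{q+1}\sum_{1\le i\le C\sr}i^{k-1}\bigl(1+\log^+(\sr/i)\bigr)^{q+1}\le C\sr^{q+1+k}=C\sr^{n+1}.\]

\medskip\emph{Meromorphic continuation}. Let $s$ range over a compact set. The bound on $p_b$ above holds with $\sr$ replaced by any constant exceeding $|s|+n+2$. So the terms with $b\ge1$ converge uniformly in trace norm.

For $b<1$ there are boundedly many $\xi$ for each $\beta$. Apply Cauchy's estimate on the polydisk of radius $2a/\sqrt t$ when $t\le1$, and of radius $2a$ when $t\ge1$. As $W_j$ is bounded, we get
\[|\{e^{-tQ}\}_\beta|\le C(2a)^{-|\beta|}\min(t^{|\beta|/2},e^{-t}).\]
By \eqref{pb}, $\{p_b(Q)\}_\beta$ is holomorphic for $\re\kappa>-|\beta|/2$. Moreover it is $\mc O((2a)^{-|\beta|})$ for all large $|\beta|$, uniformly in $b\ge0$. Thus these terms also converge uniformly, once finitely many are removed. Poles come only from the factor $\Gamma(\kappa)$ in the terms with $b=0$, and the pole at $\kappa=-l$ affects only those with $|\beta|\le2l$. This proves the first two assertions.

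\medskip\emph{Case II}: $b=0$. Here $|Q^{-\kappa}|\le e^{C\sr}$. Lemmas~\ref{gamma} and~\ref{pairing} and \eqref{cauchy} give $\|T_{\beta0}\|\le e^{C\sr}2^{-|\beta|}$. These terms have total size at most $C\sr^{q+1}$.

\medskip\emph{Case III}: $0<b<1$. This occurs only if $k\ge1$. We regroup the terms by means of the addition formula in Lemma~\ref{addition}:
\[p_b(Q)=\sum_{\beta}\{p_0(Q)\}_\beta\,E_{\kappa+|\beta|}(b^2\varrho^2)\ F_{\kappa+|\beta|}(b^2y'^2)\,\zeta^\beta(y').\]
Fix $\xi$. The $\zeta^\beta$ with $(\beta,\xi)\in\mc N$ are the monomials that transform by one given character of $L$, and $y'^2$ is invariant. Keeping only these monomials on both sides, we see that the part of the sum in \eqref{expansion} with this $\xi$ equals
\[\sum_{\beta:\ (\beta,\xi)\in\mc N}\Bigl(\{p_0(Q)\}_\beta\,E_{\kappa+|\beta|}(b^2\varrho^2)e^{-i\xi\cdot z}\Bigr)\Bigl(F_{\kappa+|\beta|}(b^2y'^2)\,\zeta^\beta(y')e^{i\xi\cdot z'}\Bigr).\]
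This gives new rank one operators $T'_{\beta\xi}$. By the bound in Case II and Lemma~\ref{addition},
\[\|T'_{\beta\xi}\|\le e^{C\sr\log\sr}\,2^{-|\beta|}\max\bigl(1,b^{2(\re\kappa+|\beta|)}\bigr).\]
Now $\kappa=\la+q/2$, and $\log(1+tt')\le\log(1+t)+\log t'$ for $t'\ge1$. So these terms have total size at most $C(\sr\log\sr)^{q+1}+\Phi_j(-\re\la)$. The first term is $\mc O(\sr^{n+1})$, because $q\le n-1$.
\end{proof}

\section{Global construction}\label{global.sec}

\subsection{The interior term}
Choose a smooth domain $X_2$ with $X_1\Subset X_2\Subset X$, for which $n^2/4$ is not a Dirichlet eigenvalue. Let $R_0(s)=(\Delta_{X_2}-s(n-s))^{-1}$ be the Dirichlet resolvent. Its poles are simple. By Weyl's law, the ranks of its residues in $|\la|\le t$ add up to $\mc O(t^{n+1})$. Define $K_0(s):\mc H\to\mc H_0$ by
\[K_0(s)\bu(w):=[R_0(s;w,\cdot),\bu]_0,\qquad w\in X_0 .\]

\begin{prop}\label{K0}
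The family $K_0(s)$ is meromorphic in the trace class. Its poles are simple, and $\rank\res K_0\le\rank\res R_0$ at each of them. The size of $K_0(s)$ is at most $C\sr^{n+1}$.
\end{prop}

\begin{proof}
Let $n^2/4+t^2\geq0$ be an eigenvalue. Its distance to $s(n-s)$ is $|\la^2+t^2|$. This is at least $d(s)^2$ if $t$ is real, and at least $|\la|^2-n^2/4$ otherwise. Hence $\|R_0(s)\|_{L^2\to L^2}\le e^{C\sr}$. Let $Z\Subset X_2\setminus\overline X_0$ be a neighbourhood of $\Sigma_0$. Interior elliptic estimates show that $R_0(s):L^2(Z)\to\mc H_0$ has norm at most $e^{C\sr}$. In other words, for any linear functional $\psi$ of norm one on $\mc H_0$, the function $v(w')=\psi(R_0(s;\cdot,w'))$ satisfies $\|v\|_{L^2(Z)}\le e^{C\sr}$.

We have $\Delta v=s(n-s)v$ in $Z$, so $e^{t\sqrt{s(n-s)}}v(w')$ is harmonic on $Z\times(-1,1)_t$. Solutions $g$ of a fixed elliptic equation with analytic coefficients satisfy $|\pl^\beta g|\le C^{|\beta|+1}\beta!\,\|g\|_{L^2}$ on compact subsets \cite{MN}. Thus, in analytic coordinates $\eta\in\rr^n$ on $\Sigma_0$, the Taylor coefficients of $v$ and $\dn v$ are bounded by $e^{C\sr}C^{|\beta|}$.

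Cut $\Sigma_0$ into finitely many small Borel sets, independent of $s$. On each of them, $R_0(s;\cdot,w')$ and its normal derivative have expansions $\sum_{\beta\in\nn_0^n}g_\beta\eta^\beta$ with
\[\|g_\beta\|_{\mc H_0}\sup|\eta^\beta|\le e^{C\sr}2^{-|\beta|}.\]
The Cauchy data of $\bu$ on $\Sigma_0$ are entire in $s$ and bounded by $e^{C\sr}\|\bu\|$. So the size estimate follows from \eqref{sum} with $p=n$. The same expansions converge locally uniformly away from the poles of $R_0$, and also near a pole $s_0$ after multiplication by $s-s_0$. This gives the other assertions.
\end{proof}

\subsection{The Fredholm equation}
Let $K(s)=(K_0(s),\dots,K_J(s)):\mc H\to\mc H$. For $f\in C_0^\infty(O)$, let $S(s)f=(R_0(s)f|_{X_0},0,\dots,0)\in\mc H$.

\begin{lemma}\label{fredholm}
The operator $I-K(s)$ is invertible for large real $s$. For $f\in C_0^\infty(O)$ we have the identity of meromorphic functions
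\begin{equation}\label{identity}
R_X(s)f|_{X_0}=\bigl((I-K(s))^{-1}S(s)f\bigr)_0 .
\end{equation}
\end{lemma}

\begin{proof}
Let $s\ge n+1$ be real. In a chart $j\ge1$, take $w\in W_j^+$ and $w'$ with $\varrho(w')=1$. Then
\[\tau\ge\frac{(\varrho-1)^2+|z-z'|^2}{2\varrho\,x'}\ge4 .\]
Since $dS$ is $x'^{-n}$ times the Euclidean area, $\int_{\{\varrho'=1\}}\tau^{-n-1}dS\le C$ uniformly for $w\in W_j^+$. By Lemma~\ref{Glarge} and unfolding,
\begin{equation}\label{small}
\sup_{w\in W_j^+}\int_{\Sigma_j}\bigl(|R_j|+|\nabla R_j|+|\nabla'R_j|+|\nabla\nabla'R_j|\bigr)\,dS(w')\longrightarrow0\quad\text{as }s\to+\infty .
\end{equation}
The same holds for $j=0$, with $X_0$ in place of $W_j^+$. Indeed, $R_0(s)=\int_0^\infty e^{-ts(s-n)}e^{-t\Delta_{X_2}}dt$, and the heat kernel and its derivatives are bounded on $\overline X_0\times\Sigma_0$ uniformly in $t>0$.

Suppose that $\bu=K(s)\bu$. Let $B$ be the supremum of $|u|+|\dn u|$ over all the $\Sigma_j$, which is finite. By \eqref{layer} and \eqref{small}, the local functions of $\bu$ and their gradients are bounded by $B/4$ if $s$ is large. Hence $B\le B/2$, so the Cauchy data vanish and $\bu=K(s)\bu=0$. As $K(s)$ is compact, $I-K(s)$ is invertible.

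Now let $u=R_X(s)f$, with $s$ large and real. The heat semigroup is a contraction on $L^\infty$, so $u$ is bounded. By local elliptic estimates on $\hh^{n+1}$, so is $\nabla u$. In a chart $j\ge1$, apply Green's formula to $G_s(w,\cdot)$ and the lift of $u$, on the intersection of $\{\varrho>1\}$ with the ball of radius $T$ about $w$. The sphere contributes $\mc O(e^{(n-s)T})$. Letting $T\to\infty$, we find
\[u(w)=\int_{\Sigma_j}\bigl(u\,\dn R_j(s;w,\cdot)-R_j(s;w,\cdot)\,\dn u\bigr)\,dS,\qquad w\in W_j^+.\]
Define $u_j\in\mc H_j$ by the same integral, with $x'^s\mc P_s\sk_s(w;\cdot)$ in place of $R_j(s;w,\cdot)$, and put $u_0=u|_{X_0}$. By \eqref{factor}, all local functions of $\bu=(u_0,\dots,u_J)$ agree with $u$. So the Cauchy data of $\bu$ are those of $u$, and $u_j=K_j(s)\bu$ for $j\ge1$. Green's formula in $X_1$ gives $u_0=K_0(s)\bu+R_0(s)f$. Thus $(I-K(s))\bu=S(s)f$. This proves \eqref{identity} for large real $s$, and the meromorphic Fredholm theorem extends it to $\cc$.
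\end{proof}

\subsection{Determinant estimates}
Set $D(s):=\det(I-K(s))$. By Lemma~\ref{fredholm}, $D$ does not vanish identically. Propositions~\ref{Kj} and~\ref{K0} and \eqref{size} give
\begin{equation}\label{Dbound}
\log|D(s)|\le C\sr^{n+1}+\sum_{j=1}^J\Phi_j(-\re\la).
\end{equation}

\begin{lemma}\label{mult}
The function $D$ is meromorphic on $\cc$, and for every $s_0\in\cc$,
\[m_X(s_0)\le\ord_{s_0}D+\rank\res_{s_0}K+\rank\res_{s_0}S .\]
Here the order is counted negatively at a pole.
\end{lemma}

\begin{proof}
Let $\Pi$ be the orthogonal projection onto $(\ker\res_{s_0}K)^\perp$, and put $P(s)=I-\Pi+(s-s_0)\Pi$. Then $T(s)=(I-K(s))P(s)$ is holomorphic near $s_0$, and $\det T(s)=(s-s_0)^{\rank\Pi}D(s)$. So $D$ is meromorphic.

By the Gohberg-Sigal factorization \cite[\S C.4]{DZ}, $T(s)^{-1}$ is the sum of a holomorphic family and finitely many terms $(s-s_0)^{-m_i}e_i(s)\otimes e_i'(s)$. The vectors $e_i$ and functionals $e_i'$ are holomorphic, and $\sum m_i=\ord_{s_0}\det T$. We have $(I-K)^{-1}=PT^{-1}$. For $f$ in the kernel of $\res_{s_0}S$, the residue of $(I-K)^{-1}Sf$ therefore lies in the span of the first $m_i$ Taylor coefficients of the vectors $Pe_i$. By \eqref{identity}, the stated bound holds for the rank of $1_O(\res_{s_0}R_X)1_O$.

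It remains to remove the cutoffs. The range of $\res_{s_0}R_X$ is annihilated by a power of $\Delta_X-s_0(n-s_0)$. By repeated use of unique continuation, restriction to $O$ is injective on this range. The kernel of $R_X(s)$ is symmetric, so the same argument applies in the other variable. Hence the cutoffs do not change the rank.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Let $n_D(t)$ be the sum of $\ord_{s_0}D$ over $|s_0-n/2|\le t$. By Lemma~\ref{mult} and the rank bounds in Propositions~\ref{Kj} and~\ref{K0}, we have $N_X(t)\le n_D(t)+Ct^{n+1}$ for $t\ge1$. For $R\ge n$, Jensen's formula now gives
\[\int_1^R\frac{N_X(t)}t\,dt\le\frac1{2\pi}\int_0^{2\pi}\log|D(\tfrac n2+Re^{i\vartheta})|\,d\vartheta+CR^{n+1}.\]
We insert \eqref{Dbound}. The set of $\vartheta$ for which $d(s)<\epsilon$ has measure $\mc O(\sqrt{R\epsilon})$, so the mean of $\sr^{n+1}$ over the circle is $\mc O(R^{n+1})$. For the terms of $\Phi_j$ we use
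\[\frac1{2\pi}\int_0^{2\pi}2(-R\cos\vartheta-l)_+\,d\vartheta=\frac2\pi\int_0^R(t^2-l^2)_+^{1/2}\,\frac{dt}t,\qquad l\ge0,\]
which is checked by differentiating in $R$. By \eqref{Mmono}, the mean of $\sum_j\Phi_j(-\re\la)$ is $\int_0^R\mc M_X(t)\,dt/t+\mc O(R)$. This proves \eqref{mainbound}. The second assertion of the theorem follows from \eqref{pointwise} and the case $\alpha=k+1$ of the next lemma. \qed

\begin{lemma}\label{diophlemma}
Let $\alpha>1$. Suppose that the modes of a cusp satisfy $\log(1/b_I)\le C(1+m)^\alpha$ whenever $b_I\ne0$. Then this cusp contributes $\mc O(R^{q+\alpha})$ to $\mc M_X(R)$.
\end{lemma}

\begin{proof}
Let $\|\cdot\|_{\mathbb T}$ denote the distance to $0$ in $\mathbb T$. Put $\mathfrak l(\beta)=\log^+(1/\|\theta_\beta\|_{\mathbb T})$ if $\theta_\beta\ne0$, and $\mathfrak l(\beta)=0$ otherwise. The hypothesis gives $\mathfrak l(\beta)\le C(1+|\beta|)^\alpha$. For each $\beta$, at most one $\xi$ with $(\beta,\xi)\in\mc N$ is shorter than a fixed $c>0$. By \eqref{Mmono}, it is enough to show that
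\[\sum_{|\beta|\le R}\mathfrak l(\beta)=\mc O(R^{q-1+\alpha}).\]
If all the $\theta_p$ have finite order, then $\mathfrak l$ is bounded and this is clear. Otherwise we may suppose that $\theta_1$ has infinite order. Fix $\beta_2,\dots,\beta_q\in[0,R]$. List the non-zero values of $\|\theta_\beta\|_{\mathbb T}$, for $0\le\beta_1\le R$, as $\epsilon_1\le\epsilon_2\le\cdots$. We have $\log^+(1/\epsilon_1)\le CR^\alpha$. For $i\ge2$, two of the first $i$ values of $\beta_1$ differ by an integer $m$ with $1\le m\le R/(i-1)$. Then $0<\|m\theta_1\|_{\mathbb T}\le2\epsilon_i$, and so
\[\log^+(1/\epsilon_i)\le C(R/(i-1))^\alpha .\]
The sum over $i$ is $\mc O(R^\alpha)$, and there are $\mc O(R^{q-1})$ choices of $\beta_2,\dots,\beta_q$.
\end{proof}

The curvature assumption was used only outside $O$, which can be taken arbitrarily large. Hence Theorem~\ref{main} also holds for smooth, compactly supported perturbations of the metric. In that case the continuation of the resolvent is provided by \eqref{identity}.

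\section{Lower bounds}\label{lower.sec}

\subsection{The examples}
Let $q=n-k\ge2$. We need an orientable, non-compact manifold $M=\Gamma_0\backslash\hh^{k+1}$ of finite volume, whose cusp cross-sections are tori. We also need a homomorphism $h:\Gamma_0\to\zz^k$ that is injective on each cusp subgroup.

For $k=1$, take a twice punctured torus, with $h$ equal to $1$ and $-1$ on the loops around the punctures. This case already gives examples in every dimension $n+1\ge4$. For $k\ge2$ we use a result of McReynolds-Reid-Stover \cite{MRS}, which is based on the virtual retractions of \cite{BHW}. It provides such an $M$ in which each cusp torus $T$ induces an injection $H_1(T;\mathbb Q)\to H_1(M;\mathbb Q)$. A generic linear map $H_1(M;\mathbb Q)\to\mathbb Q^k$ is injective on each of these subspaces, and clearing denominators gives $h$.

Let $\Gamma$ be as in Theorem~\ref{lower}. In coordinates where $\hh^{k+1}=\{y=0\}$, the group ${\rm SO}(q)$ rotates $y$, and the nearest point projection onto $\hh^{k+1}$ is $(x,y,z)\mapsto(\varrho,z)$. This projection makes $\overline X$ a bundle of closed $q$-balls over $M$. The preimage of a cusp of $M$ is a standard cusp region of rank $k$, with $A_v=\sigma(h(\gamma_v))$. So $X$ is geometrically finite. We scale the coordinates so that the cusps $\{x\ge1\}$ of $M$ are embedded and disjoint.

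Take an orthonormal basis of $L^2(S^{q-1})$ consisting of spherical harmonics $Y=Y_{mp}$ that are joint eigenfunctions of $\sigma(\zz^k)$. The functions $\phi$ on $\hh^{k+1}$ for which $\phi Y$ is $\Gamma$-invariant are the sections of a flat Hermitian line bundle over $M$. Let $\Delta_Y$ be the Laplacian of this bundle. In a cusp we can write $\phi=\sum_\xi x^{k/2}g_\xi(\log x)e^{i\xi\cdot z}$, where $(m,p,\xi)$ runs over the modes belonging to $Y$. On $g_\xi\in L^2(du)$, $u=\log x$, the operator $\Delta_Y-k^2/4$ acts as
\begin{equation}\label{ode}
-\pl_u^2+|\xi|^2e^{2u}.
\end{equation}

Call $Y$ \emph{exceptional} if $\xi=0$ occurs in some cusp. If $Y$ is not exceptional, the potentials in \eqref{ode} tend to infinity uniformly in $\xi$, so $\Delta_Y$ has discrete spectrum. If $Y$ is exceptional, its character of $\zz^k$ is trivial on the image of a cusp subgroup, which has finite index. So the character belongs to a fixed finite set. As $\sigma$ has infinite image, some linear eigenfunction has a character of infinite order. Counting monomials in the linear eigenfunctions, we see that there are only $\mc O(R^{q-1})$ pairs $(Y,j)$ with $Y$ exceptional and $m+2j\le R$. Their non-zero $b_I$ are bounded below, so they contribute $\mc O(R^q)$ to $\mc M_X(R)$.

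\subsection{Eigenvalues of the twisted Laplacians}

\begin{lemma}\label{eigen}
For non-exceptional $Y$, let $n_Y(T)$ be the number of eigenvalues of $\Delta_Y$ in $(k^2/4,k^2/4+T^2]$. With constants independent of $Y$ and $T\ge0$,
\[n_Y(T)\ge\frac T\pi\sum_{\rm cusps}\ \sum_{|\xi|<1}\log\frac1{|\xi|}+cT^{k+1}-C(1+T).\]
\end{lemma}

\begin{proof}
We first count all eigenvalues up to $k^2/4+T^2$. We use Dirichlet bracketing on the cusps and on a small ball disjoint from them. The bundle is trivial on the ball, which contributes at least $cT^{k+1}-C$.

Consider one of the boundedly many frequencies with $b=|\xi|<1$. We may assume $T>b$, since otherwise $T\log(1/b)\le1$. Let $g$ be a non-zero real solution of $-g''+b^2e^{2u}g=T^2g$ with $g(0)=0$. Its Pr\"ufer angle, defined by $\tan\vartheta=Tg/g'$ and $\vartheta(0)=0$, satisfies
\[\vartheta'=T-T^{-1}b^2e^{2u}\sin^2\vartheta .\]
At $u_1=\log(T/b)$ we therefore have $\vartheta(u_1)\ge T\log(T/b)-T/2$. By Sturm's theorem, \eqref{ode} has at least $\frac T\pi\log\frac1b-C(1+T)$ Dirichlet eigenvalues up to $T^2$ on $[0,u_1]$.

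It remains to bound the dimension of the space $U$ spanned by the eigenfunctions with eigenvalue at most $k^2/4$. In a cusp, the substitution $\phi=x^{k/2}g$ gives
\[\int_{x>1}|\nabla\phi|^2\ge\frac{k^2}4\int_{x>1}|\phi|^2-\frac k2\int_{x=1}|\phi|^2 .\]
Let $M_0$ be the complement of the open cusps. For $\phi\in U$ it follows that
\[\int_{M_0}|\nabla\phi|^2\le\frac{k^2}4\int_{M_0}|\phi|^2+\frac k2\int_{\pl M_0}|\phi|^2.\]
The trace inequality for the function $|\phi|$ then gives $\int_{M_0}|\nabla\phi|^2\le C\int_{M_0}|\phi|^2$, with $C$ independent of $Y$. Restriction to $M_0$ is injective on $U$, by analyticity. Triangulate $M_0$. The flat bundle is trivial on each simplex, so Neumann bracketing bounds $\dim U$ independently of $Y$.
\end{proof}

\subsection{From eigenvalues to resonances}

\begin{lemma}\label{resonance}
Let $t>0$, $l\in\nn_0$ and $s_0=k/2-l\pm it$. Then
\[m_X(s_0)\ge\sum_Y\dim\ker(\Delta_Y-k^2/4-t^2),\]
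where the sum is over the non-exceptional $Y$ whose degree $m$ satisfies $l-m\in2\nn_0$.
\end{lemma}

\begin{proof}
In terms of the distance $r$ to $\hh^{k+1}$, the metric is $dr^2+\cosh^2r\,g_{\hh^{k+1}}+\sinh^2r\,g_{S^{q-1}}$. If $\Delta_Y\phi=(k^2/4+t^2)\phi$, then $\Delta_X$ acts on functions $f(r)\phi Y$ by
\[-\pl_r^2-\bigl((k+1)\tanh r+(q-1)\coth r\bigr)\pl_r+\frac{k^2/4+t^2}{\cosh^2r}+\frac{m(m+q-2)}{\sinh^2r}.\]
The eigenvalue equation with eigenvalue $s(n-s)$ is hypergeometric in $\tanh^2r$. Put $\eta_\pm=\frac12(s+m-\frac k2\pm it)$. The solution regular at $r=0$, and the solution square integrable at infinity for $\re s>n$, are
\begin{align*}
g_0(r)&=\tanh^mr\,\cosh^{-s}r\ {}_2F_1(\eta_+,\eta_-;m+\tfrac q2;\tanh^2r),\\
g_\infty(r)&=\tanh^mr\,\cosh^{-s}r\ {}_2F_1(\eta_+,\eta_-;\la+1;\cosh^{-2}r).
\end{align*}
Gauss's connection formula gives their Wronskian. The radial Green's function, relative to $\cosh^{k+1}r\,\sinh^{q-1}r\,dr$, is
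\[\mc G_{m,t}(s;r,r')=\frac{\Gamma(\eta_+)\Gamma(\eta_-)}{2\,\Gamma(m+\frac q2)\,\Gamma(\la+1)}\,g_0(r)g_\infty(r'),\qquad r<r'.\]

Take $f_0,f_\infty\in C_0^\infty(\rr^+)$, supported where $\tanh^2r\le10^{-3}$ and where $\cosh^{-2}r\le10^{-3}$ respectively. Let $\mc G_{m,t}(s)$ be the pairing of the Green's function with $f_0\otimes\overline{f_\infty}$. Let $\{\phi_i\}$ be an orthonormal eigenbasis of $\Delta_Y$, with eigenvalues $k^2/4+t_i^2$. For smooth, compactly supported sections $\psi,\psi'$ and $\re s>n$,
\begin{equation}\label{series}
\langle R_X(s)f_0\psi Y,\,f_\infty\psi'Y\rangle=\sum_i\mc G_{m,t_i}(s)\langle\psi,\phi_i\rangle\langle\phi_i,\psi'\rangle .
\end{equation}
The corresponding pairings between different $Y$ vanish.

We claim that this series continues to $\cc\setminus\rr$ term by term. Let $s$ range over a compact subset of $\cc\setminus\rr$, and let $t\to+\infty$. Put $T=\max|\eta_\pm|=t/2+\mc O(1)$. Each of the two hypergeometric series has argument $u\le10^{-3}$, and is bounded by
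\[C\sum_{p\ge0}\binom{T+p}p^2(3u)^p\le C(1-\sqrt{3u})^{-2T-2}\le Ce^{t/10}.\]
Also $|\Gamma(\eta_+)\Gamma(\eta_-)|\le Ct^Ce^{-\pi t/2}$. So $\mc G_{m,t}(s)=\mc O(e^{-t})$, which proves the claim.

Suppose $l-m\in2\nn_0$. The terms of \eqref{series} that can be singular at $s_0$ are those with $t_i=t$. For these, exactly one of $\Gamma(\eta_\pm)$ has a pole, and the other Gamma factors are finite and non-zero. The functions $g_0,g_\infty$ are analytic and not identically zero. For each $m$ we can therefore choose $f_0,f_\infty$ so that $\res_{s_0}\mc G_{m,t}\ne0$. On these test functions, the residue of $R_X$ is a sesquilinear form that is block diagonal in $Y$. Each block is a non-zero multiple of the form of the projection onto $\ker(\Delta_Y-k^2/4-t^2)$. This gives the rank bound.
\end{proof}

\subsection{Proof of Theorem \ref{lower} and Corollary \ref{liouville}}
The point $s_0$ in Lemma~\ref{resonance} satisfies $|s_0-n/2|^2=(l+q/2)^2+t^2$. Hence
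\[N_X(R)\ge2\sum_{(Y,j)}n_Y\Bigl(\sqrt{R^2-(m+2j+q/2)^2}\Bigr),\]
where the sum is over non-exceptional $Y$ and $j\ge0$ with $m+2j+q/2\le R$. There are $\mc O(R^q)$ such pairs, and for large $R$ at least $cR^q$ of them have $m+2j+q/2\le R/2$. Lemma~\ref{eigen} gives
\[N_X(R)\ge\mc M_X(R)+cR^{q+k+1}-CR^{q+1}.\]
Since $k\ge1$, this proves Theorem~\ref{lower}.

Now take $X=X_\theta$. On the lattice $L$ of a cusp, the first component of $h$ equals $\nu v^*$, with $\nu$ a positive integer and $v^*\in L^*$ primitive. We may take $\theta_1=-\theta_2=2\pi\theta\nu v^*$, and $\theta_p=0$ for $p>2$. The map $t\mapsto2\pi tv^*$ embeds $\rr/\zz$ in $\mathbb T$, so
\[\|\theta_\beta\|_{\mathbb T}\asymp\|(\beta_1-\beta_2)\nu\theta\|.\]
If $\log(1/\|m\theta\|)=\mc O(m^\alpha)$, then Lemma~\ref{diophlemma} applies to every cusp. Since $q+\alpha\ge n+1$, \eqref{pointwise} gives $N_X(R)=\mc O(R^{q+\alpha})$.

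In the other direction, there are at least $cm^{q-1}$ indices $\beta$ with $\beta_1-\beta_2=m$ and $|\beta|\le2m$. Each of them has $0<\|\theta_\beta\|_{\mathbb T}\le C\|m\theta\|$. By \eqref{Mmono} and Theorem~\ref{lower},
\[N_{X_\theta}(3m)\ge c\,m^{q}\log\frac1{\|m\theta\|}\qquad\text{for all large }m .\]
This proves the converse implication. Finally, the irrational $\theta$ that satisfy $\|m\theta\|<e^{-\Psi(3m)}$ for infinitely many $m$ form a dense $G_\delta$ set. For these, the last inequality gives $\limsup N_{X_\theta}(R)/\Psi(R)=\infty$. \qed

\appendix
\section{Special function estimates}

We write $(z)_l=z(z+1)\cdots(z+l-1)$.

\begin{lemma}\label{gamma}
If $z=\pm s+p$ with $p\in\frac12\zz$, then $|(z)_l|\ge c\,d(s)^2\,3^{-l}\,l!$ for all $l\ge0$, with $c$ independent of $p$. If moreover $|p|\le n+1$, then $\log|\Gamma(z)|=\pm\re s\,\log\sr+\mc O(\sr)$.
\end{lemma}

\begin{proof}
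Consider the real parts of the $l$ factors of $(z)_l$. The positive ones, in increasing order, are at least $d(s),1,2,\dots$, and the same holds for the moduli of the negative ones. So for $l\ge2$ we have $|(z)_l|\ge d(s)^2\,l_1!\,l_2!$ with $l_1+l_2=l-2$. This is at least $d(s)^22^{-l}(l-2)!$, which gives the first bound.

We have $d(s)\le|\sin\pi z|\le e^{\pi|z|}$. Stirling's formula and the reflection formula therefore give $\log|\Gamma(z)|=\re z\,\log(1+|z|)+\mc O(\sr)$. Since $1+|z|\le\sr$, we also have $0\le(1+|z|)\log\frac{\sr}{1+|z|}\le\sr$. The second bound follows.
\end{proof}

\begin{lemma}\label{Glarge}
For real $s\ge n+1$ and $\tau\ge4$,
\[|G_s|+|\nabla G_s|+|\nabla'G_s|+|\nabla\nabla'G_s|\le Cs^{n+2}\tau^{-s},\]
where $\nabla,\nabla'$ are the hyperbolic gradients in $w$ and $w'$.
\end{lemma}

\begin{proof}
The binomial series for $(1-\frac12)^{-s}$ gives $(s)_{2l}\le2^{s+2l}(2l)!$. Also $(\la+1)_l\ge l!$ and $\Gamma(s)/\Gamma(\la+1)\le Cs^n$. So the $l$-th term of \eqref{G} is at most $Cs^n\tau^{-s}(2/\tau)^{2l}$. Applying $\tau\pl_\tau$ multiplies this term by $-(s+2l)$. Finally, $\nabla\tau$, $\nabla'\tau$ and $\nabla\nabla'\tau$ are $\mc O(\tau)$.
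\end{proof}

For $\nu\notin\zz$, define
\[F_\nu(t):=\sum_{i\ge0}\frac{(t/4)^i}{i!\,(\nu+1)_i},\qquad E_\nu(t):=F_{-\nu}(t)+\frac{\Gamma(-\nu)}{\Gamma(\nu)}\Bigl(\frac t4\Bigr)^\nu F_\nu(t),\]
with $\re t>0$ in the second formula. The modified Bessel functions are then
\begin{equation}\label{IK}
I_\nu(t)=\frac{(t/2)^\nu}{\Gamma(\nu+1)}F_\nu(t^2),\qquad K_\nu(t)=\frac{\Gamma(\nu)}2(t/2)^{-\nu}E_\nu(t^2).
\end{equation}

\begin{lemma}\label{addition}
Let $0<b<1$, $(\mu,y,z)\in W_j$ and $|y'|<a$. Uniformly in $b$ and $l\in\nn_0$,
\[|F_{\kappa+l}(b^2y'^2)|\le e^{C\sr},\qquad|E_{\kappa+l}(b^2\varrho^2)|\le e^{C\sr\log\sr}\max\bigl(1,b^{2(\re\kappa+l)}\bigr).\]
Moreover,
\[p_b(Q)=\sum_{\beta\in\nn_0^q}\{p_0(Q)\}_\beta\,E_{\kappa+|\beta|}(b^2\varrho^2)\,F_{\kappa+|\beta|}(b^2y'^2)\,\zeta^\beta(y').\]
\end{lemma}

\begin{proof}
By Lemma~\ref{gamma}, $|F_{\pm(\kappa+l)}(t)|\le Cd(s)^{-2}$ for $t$ in a bounded set, and
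\[\Bigl|\frac{\Gamma(-\kappa-l)}{\Gamma(\kappa+l)}\Bigr|=\Bigl|\frac{\Gamma(-\kappa)}{\Gamma(\kappa)\,(\kappa)_l\,(\kappa+1)_l}\Bigr|\le e^{C\sr\log\sr}\frac{9^l}{(l!)^2}.\]
By \eqref{ReQ} with $y'=0$, we have $|(b^2\varrho^2/4)^{\kappa+l}|\le e^{C\sr}C^lb^{2(\re\kappa+l)}$. This proves the bounds.

For the identity, first take real points with $\mu>0$ and $y'\neq0$. Then $Q=\varrho^2+|y'|^2-2\varrho|y'|\cos\phi$, where $\cos\phi=y\cdot y'/(\varrho|y'|)$. Also $p_b(Q)=2(b/2)^\kappa Q^{-\kappa/2}K_\kappa(b\sqrt Q)$. Since $|y'|<\varrho$, Gegenbauer's addition theorem \cite[\S11.41]{Wa} applies, and reads
\[p_b(Q)=2\,\Gamma(\kappa)\,(\varrho|y'|)^{-\kappa}\sum_{l\ge0}(\kappa+l)\,K_{\kappa+l}(b\varrho)\,I_{\kappa+l}(b|y'|)\,C_l^\kappa(\cos\phi).\]
By \eqref{IK}, the $l$-th term is $E_{\kappa+l}(b^2\varrho^2)F_{\kappa+l}(b^2y'^2)$ times
\[\Gamma(\kappa)\,\varrho^{-2\kappa}(|y'|/\varrho)^l\,C_l^\kappa(\cos\phi).\]
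By the generating function of the Gegenbauer polynomials, this is the part of $\Gamma(\kappa)Q^{-\kappa}$ of degree $l$ in $y'$. This proves the identity at such real points. If $q=0$, it is just \eqref{IK}. By \eqref{cauchy} and the bounds above, which hold on any bounded subset of $\mc W_j$, the series converges locally uniformly. The identity therefore extends to complex points by analytic continuation.
\end{proof}

\end{document}
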